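\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\mass}{\mathbf m}
\newcommand{\ext}{{\textstyle\bigwedge^2}}

\title[Density of uniruled divisors]{Density of uniruled divisors on holomorphic symplectic varieties of $K3^{[n]}$-type}
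\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on every polarized irreducible holomorphic symplectic variety $(X,H)$ of $K3^{[n]}$-type, the union of the uniruled divisors in the multiples of $H$ is dense for the Euclidean topology. No polarization type is excluded and no genericity is assumed. The main tool is an estimate, polynomial in the degree of the ruling, for the speed at which a uniruled divisor moves when $X$ is deformed.
\end{abstract}

\maketitle

\section{Introduction}

Every projective $K3$ surface contains a rational curve, by the theorem of Bogomolov and Mumford. Chen, Gounelas and Liedtke \cite{CGL} showed that it contains infinitely many, and Chen and Lewis \cite{CL} showed that on a very general one their union is dense for the Euclidean topology. This paper concerns the analogous density problem in higher dimension.

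A compact K\"ahler manifold is \emph{irreducible holomorphic symplectic} if it is simply connected and its holomorphic $2$-forms are the multiples of a symplectic form $\sigma$. It is of \emph{$K3^{[n]}$-type} if it deforms to the Hilbert scheme of $n$ points on a $K3$ surface. On such manifolds the role of rational curves is played by the following divisors.

\begin{definition}
A prime divisor is \emph{uniruled} if it is covered by rational curves. An effective divisor is uniruled if all its components are.
\end{definition}

Charles, Mongardi and Pacienza \cite[Theorem 1.2]{CMP} proved that if $(X,H)$ is a polarized variety of $K3^{[n]}$-type, outside finitely many components of the moduli space, then some linear system $|mH|$ contains a uniruled divisor. We show that such a divisor can always be found through any prescribed open set.

\begin{thm}\label{thm:main}
Let $n\geq2$, let $X$ be a projective irreducible holomorphic symplectic variety of $K3^{[n]}$-type, and let $H$ be an ample line bundle on $X$. For every non-empty subset $U\subset X$ which is open for the Euclidean topology, the following holds:
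\begin{enumerate}
\item some prime uniruled divisor meets $U$;
\item for some $m>0$, the linear system $|mH|$ contains a uniruled divisor which meets $U$.
\end{enumerate}
In particular, the rational curves of $X$ are dense for the Euclidean topology.
\end{thm}

We compare this with earlier work. The exceptions in \cite{CMP} come from an obstruction, found by Oberdieck, Shen and Yin \cite{OSY}, to ruling a divisor by curves of primitive class. Mongardi and Pacienza removed them by using non-primitive classes \cite[Theorem 1.5]{MP}. They also deduced from \cite{CL} that Euclidean density holds for a \emph{very general} polarized variety of $K3^{[n]}$-type \cite[Theorem 1.6]{MP}. Beri, Mongardi and Pacienza \cite[Theorem 1.4 and Remark 1.5]{BMP} obtained infinitely many uniruled divisors, that is, \emph{Zariski} density, unless $X$ is defined over $\overline\Q$ and has Picard number one. Theorem \ref{thm:main} gives Euclidean density at every point of every moduli space.

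\begin{rmk}
If $X$ has Picard number one and $H$ is primitive, then the divisors in (1) belong to multiples of $H$, and Theorem \ref{thm:main} is a stronger form of \cite[Conjecture 1.2]{BMP} for $X$. For higher Picard number we do not prove that the divisor in (2) can be taken prime.
\end{rmk}

\begin{rmk}\label{rmk:kummer}
The proof also gives both conclusions for varieties of generalized Kummer type with maximal Picard number. This is the other case which is left out of \cite[Theorem 1.4]{BMP} over $\overline\Q$.
\end{rmk}

Call a non-empty open subset of $X$ a \emph{gap} if it meets no uniruled divisor. We exclude gaps in three steps.

(a) A gap persists on deformations of $(X,H)$ at distance $cd^{-2}$, as far as divisors ruled in degree at most $d$ are concerned (Section 3).

(b) When the Picard number is small, Noether--Lefschetz divisors come closer to $X$ than this. The new uniruled divisors which appear there converge to positive currents on $X$ which avoid the gap and have transcendental classes (Section 4).

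(c) By Ratner's theorem, these currents can be carried to a variety with a parabolic automorphism, where they cannot exist. When the Picard number is large, we reach such a variety by twisting a Lagrangian fibration instead (Section 5).

Several ingredients are borrowed. Gluing two rulings in order to deform them is the regeneration method of \cite{CGL,MP}. Ratner's theorem was brought to periods by Verbitsky \cite{VeErg}, and was combined with positive currents in \cite{SSV}. Lemma \ref{lem:normal} adapts the argument for the hyperbolicity of Fatou sets which goes back to \cite{DS}. Our use of parabolic automorphisms follows \cite{AVaut,AC}, and twisting fibrations to find rational curves is an idea of Bogomolov and Tschinkel \cite{BT}.

\medskip
We work over $\C$. Open sets are Euclidean unless stated otherwise.

\section{Varieties of $K3^{[n]}$-type and their uniruled divisors}

This section collects the known results that we need. They also hold for the generalized Kummer type.

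\subsection{Lattices and periods}
Let $\Lambda$ be the even lattice $H^2(X,\Z)$, with the Beauville--Bogomolov form $q$. We use $q$ to identify $H_2(X,\Z)$, modulo torsion, with the dual lattice inside $\Lambda_\Q$. If $X$ is projective, we write $\rho$ for its Picard number, $T=\NS(X)^\perp$ for its transcendental lattice and $t$ for the rank of $T$. The map
\[p:T_\R\to\C,\qquad p(x)=q(\sigma,x),\]
is surjective, and it is injective on $T_\Q$.

Let $\mathfrak M$ be the component of the moduli space of marked manifolds which contains $X$. The monodromy group $\Gamma$ has finite index in $O(\Lambda)$ and acts on $\mathfrak M$. The following statements are due to many authors; see \cite{Huy,VeTor,Mar11} for (1), \cite{Mar11,AV15,AV17} for (2), and \cite{BM,Mar14,Mat17} for (3).

\begin{thm}\label{thm:known}
\begin{enumerate}
\item The period map of $\mathfrak M$ is surjective. Two marked manifolds in $\mathfrak M$ with the same period are bimeromorphic and have the same positive cone. They are isomorphic as marked manifolds if they share a K\"ahler class. A manifold carrying an integral $(1,1)$-class of positive square is projective.
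\item There are a constant $c_0$ and a $\Gamma$-invariant set of \emph{wall classes} $\delta\in\Lambda$, with $-c_0\leq q(\delta)<0$, having the following property. The K\"ahler cones of the manifolds in $\mathfrak M$ with a given period are exactly the chambers cut out in the positive cone by the \emph{walls} $\delta^\perp$, where $\delta$ runs over the wall classes of type $(1,1)$.
\item On a projective member of $\mathfrak M$, a non-zero nef class $f\in\NS$ with $q(f)=0$ is proportional to $\pi^*c_1(\mathcal O(1))$ for a Lagrangian fibration $\pi$ onto $\PP^n$.
\end{enumerate}
\end{thm}

\subsection{Rulings}
Let $X$ be projective and let $D\subset X$ be a prime uniruled divisor. Choose a resolution $\widehat D$ on which the maximal rationally connected fibration is a morphism $\widehat D\to B$, with $B$ smooth. The pull-back of $\sigma$ comes from a form $\sigma_B$. As $\sigma|_D$ has rank $2n-2$, the base $B$ has dimension $2n-2$ and $\sigma_B^{n-1}\neq0$. The images of the general fibres are the \emph{ruling curves} of $D$, and we call their class $\ell_D$ a \emph{ruling class}. They are the leaves of the kernel of $\sigma|_D$.

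For a $(1,1)$-class $\alpha$, the number $q(D,\alpha)$ is a fixed positive multiple of
\[\int_D\alpha\wedge(\sigma\bar\sigma)^{n-1}=q(\alpha,\ell_D)\int_B(\sigma_B\bar\sigma_B)^{n-1}.\]
Hence $[D]$ is a positive multiple of $\ell_D$.

\begin{prop}\label{prop:exist}
There is a constant $q_0$, depending only on the deformation type, such that every primitive class $\beta\in H_2(X,\Z)$ which is ample and has $q(\beta)\geq q_0$ is a sum of ruling classes.
\end{prop}

\begin{proof}
By \cite[Theorem 4.5 and Proposition 4.6]{CMP}, the genus zero stable maps of class $\beta$ cover a divisor when $q(\beta)\geq n-1$. See also \cite[Theorem 0.1]{OSY}, and \cite[Proposition 2.1]{MP} for the Kummer type. Take an irreducible family of such maps covering a divisor. After a base change and shrinking, its base $P$ is smooth and its domain is a tree of copies of $P\times\PP^1$, glued along sections.

A holomorphic $2$-form on $P\times\PP^1$ comes from $P$. Restricting to the sections, we see that $\sigma$ induces the same form $\sigma_P$ on all the copies. One copy dominates a divisor, so $\sigma_P^{n-1}\neq0$. Consider the image of any copy whose curves are not contracted. On it $\sigma$ has rank at least $2n-2$, and the curves are tangent to the kernel of $\sigma$. This image is therefore a divisor, and the curves are covers of its ruling curves.
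\end{proof}

\subsection{Currents}
For an open subset $U$ of a compact K\"ahler manifold, let $\cP(U)$ be the convex cone of classes of closed positive $(1,1)$-currents vanishing on $U$. Positive currents with bounded classes have bounded mass, so they form a weakly relatively compact set. Hence $\cP(U)$ is closed.

The same argument works in a smooth family $\cY$ of compact K\"ahler manifolds. Let $\cU\subset\cY$ be open, let the fibres $Y_j$ converge to a fibre $Y$, and let $\theta_j\to\theta$. Then
\begin{equation}\label{eq:closed}
\theta_j\in\cP(\cU\cap Y_j)\text{ for all large }j\quad\Longrightarrow\quad\theta\in\cP(\cU\cap Y).
\end{equation}

\section{Deforming uniruled divisors}

Let $H$ be very ample on $X$. Slicing the Hilbert scheme, we obtain a smooth projective family $\cX\subset S\times\PP^r$ over a smooth irreducible quasi-projective base, with $X_0=X$ for some $0\in S$, which at each point is the universal deformation of the polarized fibre. Fix a small closed coordinate ball $\Delta\subset S$ centred at $0$. Let $\omega$ be the Fubini--Study form. We give $\cX$ the product metric over $\Delta$.

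The rational curves of degree at most $d$ contained in fibres sweep out a Zariski closed subset of $\cX$, by properness of the space of stable maps. This subset contains no fibre, since the fibres are not uniruled. Let $\cD_d$ be the union of its components of codimension one. It is a Cartier divisor, flat over $S$, and every fibre $\cD_{d,s}$ is uniruled.

In this section, constants depend on the family and on $\Delta$, but never on $d$.

\subsection{The divisors $\cD_d$}

\begin{prop}\label{prop:glue}
Let $D_1,D_2\subset X_s$ be prime uniruled divisors whose ruling classes $\ell_1,\ell_2$ are not proportional. Assume that $q(\ell_1,\ell_2)>0$ and $\ell_1+\ell_2\in\Q H$. Then $D_1\cup D_2\subset\cD_d$ for $d\geq q(H,\ell_1+\ell_2)$.
\end{prop}

\begin{proof}
Let $\widehat D_i\to B_i$ and $\sigma_{B_i}$ be as in Section 2.2. Since $D_2\cdot\ell_1>0$, there is a subvariety of $\widehat D_1\times_{X_s}\widehat D_2$ which is generically finite and dominant over $B_1$. The pull-backs of $\sigma_{B_1}$ and $\sigma_{B_2}$ to it agree, so it also dominates $B_2$. Its general point gives a stable map whose two components are ruling curves of $D_1$ and $D_2$. Let $M$ be an irreducible component of $\overline M_0(X_s,\ell_1+\ell_2)$ containing these maps.

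If the general member of $M$ had irreducible domain, the curves of $M$ would sweep out an irreducible subvariety containing $D_1\cup D_2$, hence all of $X_s$. So the general member has two components. They have classes $\ell_1,\ell_2$ and sweep out $D_1,D_2$, so they are ruling curves. We obtain dominant rational maps $M\dashrightarrow B_i$ under which the forms $\sigma_{B_i}$ have the same pull-back. The general fibres of both maps are tangent to the kernel of this pull-back and have its dimension. Two distinct curves can be glued in only finitely many ways, so $M\dashrightarrow B_1\times B_2$ is generically finite onto its image. Hence the kernel is zero and $\dim M=2n-2$.

The class $\ell_1+\ell_2$ stays of Hodge type over $S$. By \cite[Proposition 3.1 and its proof]{CMP}, a component $\mathcal M\supset M$ of the space of stable maps to fibres of $\cX\to S$ has dimension at least $\dim S+2n-2$. Consider the part of the universal curve over $M$ which maps to $D_i$. At its general point, the evaluation map from the universal curve over $\mathcal M$ to $\cX$ is quasi-finite. A component of the universal curve through this point thus has an image of dimension at least $\dim\cX-1$. This image contains $D_i$, and it is a component of $\cD_d$.
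\end{proof}

\begin{lem}\label{lem:degree}
There is a constant $C_1$ such that $\deg\cD_{d,s}\leq e^{C_1d}$ for all $d\geq1$ and all $s$.
\end{lem}

\begin{proof}
By flatness we may fix a very general $s$, so that all the $\cD_{d,s}$ are reduced. Let $X_s$ be cut out by equations of degree at most $a$. The $(r+1)$-tuples of polynomials of degree at most $d$ in one variable which satisfy these equations form a cone in $\C^{(r+1)(d+1)}$, again cut out in degree at most $a$. By B\'ezout's theorem \cite[\S12.3]{Fu}, the degrees of its irreducible components add up to at most $a^{(r+1)(d+1)}$.

Evaluation at the origin is linear, so it does not increase degrees. A component whose general member defines a non-constant map is sent into the cone over a proper subvariety of $X_s$. These subvarieties cover $\cD_{d,s}$, so each component of $\cD_{d,s}$ is one of them.
\end{proof}

\subsection{The speed of a uniruled divisor}
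We need an inequality of Hardy type whose constant does not depend on the curve. Gradients are taken for the metric induced by $u$, whose area form is $u^*\omega$.

\begin{lem}\label{lem:hardy}
There is a constant $C=C(r)$ with the following property. Let $u:\PP^1\to\PP^r$ be holomorphic and non-constant, let $w\geq0$ be smooth on $\PP^1$, and let $G=\log|z-y|$ for some $y\in\C$. Then
\[\int w\,|\nabla G|\,u^*\omega\leq C\int(w+|\nabla w|)\,u^*\omega.\]
\end{lem}

\begin{proof}
Embed $\PP^r$ isometrically in a Euclidean space. Holomorphic curves are minimal in $\PP^r$, so their Euclidean mean curvature is bounded in terms of $r$. The Michael--Simon inequality \cite{MS,HS} gives
\[\|g\|_{L^2}\leq C\int(g+|\nabla g|)\,u^*\omega\]
for Lipschitz functions $g\geq0$. The finitely many branch points are removed by cut-offs whose gradients tend to zero in $L^1$.

Let $I$ be the integral to be estimated; it is finite. For $L>0$ and $j\in\Z$, put $\chi_j=\max(0,1-|G/L-j|)$. Then $\sum\chi_j=1$ and $\sum|\nabla\chi_j|\leq2|\nabla G|/L$. By conformal invariance, the integral of $|\nabla G|^2$ over the support of $\chi_j$ is $4\pi L$. Therefore
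\[I\leq\sqrt{4\pi L}\,\sum_j\|w\chi_j\|_{L^2}\leq C\sqrt{4\pi L}\left(\int(w+|\nabla w|)\,u^*\omega+\frac{2I}L\right).\]
For $L$ large in terms of $C$, the last term is absorbed by the left-hand side.
\end{proof}

The following is the key estimate.

\begin{prop}\label{prop:speed}
Let $w>0$ be a smooth function on $\cX$ over $\Delta$, with $|dw|\leq\lambda w$ for some $\lambda\geq1$. Put $\mass(s)=\int_{\cD_{d,s}}w\,\omega^{2n-1}$. Then
\[\mass(s)\leq\mass(0)\exp(Cd\lambda^2|s|)\qquad(s\in\Delta),\]
where $C$ is independent of $d$, $w$ and $\lambda$.
\end{prop}

\begin{proof}
Let $\partial$ be one of the holomorphic coordinate vector fields on $\Delta$. Fix a smooth lift $\xi_0$ of $\partial$ to $\cX$, of type $(1,0)$, and a holomorphic family of symplectic forms on the fibres. Take $s$ general and let $D$ be a component of $\cD_{d,s}$. At a general point $x\in D$, the vector $\partial$ has a lift $\xi$ tangent to $\cD_d$, which is unique modulo $T_xD$. Let $\nu(x)$ be the norm of $\xi-\xi_0$ in $T_xX_s/T_xD$. We claim that
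\begin{equation}\label{eq:speed}
\int_Dw\,\nu\,\omega^{2n-1}\leq Cd\lambda\int_Dw\,\omega^{2n-1}.
\end{equation}

Each component of $\cD_d$ is dominated by a family $P\times\PP^1$ of rational curves of degree at most $d$ in fibres. We may assume that the evaluation map is generically finite and that $P$ is smooth over $S$. As $s$ is general, some component $P'$ of $P_s$ gives a generically finite dominant map $\ev:P'\times\PP^1\to D$.

Let $u:\PP^1\to D$ be a general curve of this family. Differentiating the family along a lift of $\partial$ to $P$, we get a holomorphic section $\xi$ of $u^*T\cX$ which lifts $\partial$ and is tangent to $\cD_d$. The difference $\zeta=\xi-\xi_0\circ u$ is a smooth section of $u^*TX_s$, and $\bar\partial\zeta=-u^*\bar\partial\xi_0$. Define a smooth $(1,0)$-form on $\PP^1$ by
\[a(z)\,dz=\sigma(\zeta,u'(z))\,dz.\]
Then $|\partial a/\partial\bar z|\leq C|u'|^2$, and $a=O(|z|^{-2})$ at infinity. The Cauchy--Pompeiu formula gives
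\begin{equation}\label{eq:cauchy}
|a(z)|\leq C\int_{y\in\C}\frac{(u^*\omega)(y)}{|z-y|}.
\end{equation}

The hyperplane $T_xD$ is the $\sigma$-orthogonal of $u'$. Hence $\nu\leq C|a|/|u'|$ almost everywhere along the curve. Note that $1/(|z-y|\,|u'|)$ is the norm of the gradient of $\log|z-y|$, and that $\int u^*\omega\leq d$. So \eqref{eq:cauchy}, Fubini's theorem and Lemma \ref{lem:hardy} yield
\begin{equation}\label{eq:curve}
\int_{\PP^1}w\,\nu\,u^*\omega\leq Cd\lambda\int_{\PP^1}w\,u^*\omega.
\end{equation}

On every complex hyperplane in a tangent space of a fibre, both $\omega^{2n-1}$ and $\omega\wedge(\sigma\bar\sigma)^{n-1}$ are positive volume forms. By compactness their ratio is uniformly bounded above and below. Moreover $\ev^*\sigma$ comes from a form $\sigma_{P'}$ on $P'$. Thus, for any measurable function $g\geq0$ on $D$,
\[\deg(\ev)\int_Dg\,\omega\wedge(\sigma\bar\sigma)^{n-1}=\int_{u\in P'}\Big(\int_{\PP^1}g\,u^*\omega\Big)(\sigma_{P'}\bar\sigma_{P'})^{n-1}.\]
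Integrating \eqref{eq:curve} over $P'$ proves \eqref{eq:speed}.

The function $\mass$ is continuous, by the Poincar\'e--Lelong formula. It is the direct image of the current $[\cD_d]\wedge w\,\omega^{2n-1}$, so its distributional differential is the direct image of $[\cD_d]\wedge dw\wedge\omega^{2n-1}$. The critical locus of $\cD_d\to S$ has measure zero in $\cD_d$. Hence this differential is locally integrable, and for almost every $s$
\[\partial\mass(s)=\int_{\cD_{d,s}}\iota_\xi(dw\wedge\omega^{2n-1}).\]
The integrand does not depend on the lift $\xi$, which we may take of norm at most $C+\nu$. By \eqref{eq:speed},
\[|\partial\mass|\leq C\lambda\int_{\cD_{d,s}}w\,(1+\nu)\,\omega^{2n-1}\leq Cd\lambda^2\,\mass.\]
If $\cD_d$ is not empty, it follows that $\log\mass$ is Lipschitz with constant $Cd\lambda^2$.
\end{proof}

\begin{cor}\label{cor:gap}
Suppose that $X$ has a gap. Then there are $c>0$ and an open set $\cU\subset\cX$ meeting $X$ such that $\cD_{d,s}\cap\cU=\emptyset$ whenever $d$ is large and $|s|\leq cd^{-2}$.
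\end{cor}

\begin{proof}
Choose open neighbourhoods $\cU\Subset\cU'$ in $\cX$ of a point of the gap, and a smooth function $0\leq\chi\leq1$ which equals $1$ on $\cU'$ and vanishes on the complement of the gap in $X$. Take $w=\exp((C_1+2)d\chi)$, so that $\lambda=O(d)$.

As $w=1$ on $\cD_{d,0}$, Lemma \ref{lem:degree} gives $\mass(0)\leq e^{C_1d}$. For $c$ small and $|s|\leq cd^{-2}$, Proposition \ref{prop:speed} gives $\mass(s)\leq e^{(C_1+1)d}$. If $\cD_{d,s}$ meets $\cU$, then by Lelong's inequality its volume in $\cU'$ is at least some fixed $c_1>0$. In that case $\mass(s)\geq c_1e^{(C_1+2)d}$, which is impossible for large $d$.
\end{proof}

\section{Positive currents in transcendental classes}

We keep the notation of Section 3. Let $V=\ker p\subset T_\R$. It has dimension $t-2$, and $q$ is negative definite on it. Choose a Euclidean norm on $T_\R$ such that $|x|^2=-q(x)/q(H)$ for $x\in V$.

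The wall classes of type $(1,1)$ on $X$ are orthogonal to $V$. By Theorem \ref{thm:known}(2), it follows that
\begin{equation}\label{eq:kahler}
aH+\kappa\text{ is a K\"ahler class whenever }\kappa\in V\text{ and }a>|\kappa|.
\end{equation}

Project $H_2(X,\Z)$ orthogonally to $H^\perp$ and intersect the image with $T_\Q$. This gives a lattice $L\subset T_\R$. We say that a unit vector $\kappa\in V$ is \emph{well approximable} if there are primitive vectors $k_j\in L$ with
\[k_j/|k_j|\to\kappa\qquad\text{and}\qquad|k_j|\,|p(k_j)|\to0.\]
Since $p$ is injective on $L$, this forces $|k_j|\to\infty$.

\begin{lem}\label{lem:dioph}
If $t\geq7$, there is a subspace $V'\subset V$ of dimension $t-6$ all of whose unit vectors are well approximable.
\end{lem}

\begin{proof}
For $Q\geq1$, consider the norm $\|x\|_Q=\max(|x|,Q|p(x)|)$. Its unit ball has volume at least $cQ^{-2}$. By Minkowski's second theorem, the product of the successive minima of $L$ is $O(Q^2)$, and all of them are bounded below. So there are $t-4$ independent vectors in $L$ with $\|\cdot\|_Q=O(Q^{2/5})$. Their real span contains a subspace $V_Q\subset V$ of dimension $t-6$. Let $V'$ be the limit of $V_Q$ along some sequence $Q\to\infty$.

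Write a unit vector $\kappa\in V'$ as a limit of vectors $\kappa_Q\in V_Q$. Rounding the coordinates of $Q^{1/2}\kappa_Q$ gives $k\in L$ with $\|k-Q^{1/2}\kappa_Q\|_Q=O(Q^{2/5})$. Then $k/|k|\to\kappa$ and $|k|\,|p(k)|=O(Q^{1/2-3/5})$. Both properties survive when $k$ is replaced by the primitive vector on its ray.
\end{proof}

\begin{prop}\label{prop:currents}
Suppose that $X$ has a gap, let $\cU$ be as in Corollary \ref{cor:gap}, and put $U_0=\cU\cap X$. Then $H+\kappa\in\cP(U_0)$ for every well approximable $\kappa$.
\end{prop}

\begin{proof}
Write $k=k_j$; all asymptotics are for $j\to\infty$. Let $\sigma_s$ be a holomorphic family of symplectic forms. The functions $s\mapsto q(\sigma_s,k/|k|)$ converge to $s\mapsto q(\sigma_s,\kappa)$. This limit vanishes at $0$, and its differential there is non-zero by the local Torelli theorem. Hence $k$ is of type $(1,1)$ at some point $s=s_j$ with
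\begin{equation}\label{eq:close}
|s|=O\big(|p(k)|/|k|\big)=o(|k|^{-2}).
\end{equation}
Moving $s$ slightly in the Hodge locus of $k$, we may assume that $\NS(X_s)_\Q=\Q H\oplus\Q k$. As $k$ is primitive in $L$, every curve class on $X_s$ has the form $aH+bk$ with $a\in\Q$ and $b\in\Z$.

Fix $1<\mu<\sqrt3$. By the definition of $L$, there are classes
\[\beta_\pm=a_\pm H\pm k\in H_2(X_s,\Z),\qquad a_\pm=\mu|k|+O(1).\]
They are primitive and their squares tend to infinity. Moreover $\beta_\pm/|k|$ tends to $\mu H\pm\kappa$, which is K\"ahler on $X$ by \eqref{eq:kahler}. So $\beta_\pm$ are ample on $X_s$ for large $j$. By Proposition \ref{prop:exist}, they are sums of ruling classes.

A ruling class $aH+bk$ pairs positively with both $\beta_+$ and $\beta_-$. Since $q(k)=-(1+o(1))q(H)|k|^2$, this gives
\[a\geq\frac{|b|\,|k|}{\mu+o(1)}.\]
In a decomposition $\beta_+=\sum(a_iH+b_ik)$ into ruling classes, we therefore have $\sum|b_i|\leq\mu^2+o(1)<3$ and $\sum b_i=1$. So exactly one $b_i$ is non-zero, and it equals $1$. Arguing in the same way with $\beta_-$, we find prime uniruled divisors $D_\pm\subset X_s$ with ruling classes
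\[\ell_\pm=a'_\pm H\pm k,\qquad\mu^{-1}-o(1)\leq a'_\pm/|k|\leq\mu+o(1).\]

These classes are not proportional, $q(\ell_+,\ell_-)>0$, and $\ell_++\ell_-\in\Q H$. By Proposition \ref{prop:glue}, $D_+\subset\cD_d$ for some $d$ comparable to $|k|$. By \eqref{eq:close} and Corollary \ref{cor:gap}, $D_+$ does not meet $\cU$ when $j$ is large. Hence $H+k/a'_+\in\cP(\cU\cap X_s)$. By \eqref{eq:closed}, we get $H+c\kappa\in\cP(U_0)$ for some $c\in[\mu^{-1},\mu]$. Now let $\mu$ tend to $1$.
\end{proof}

By convexity, we obtain the following.

\begin{cor}\label{cor:W}
Suppose that $X$ has a gap and that $t\geq7$. Then the space $W=\R H\oplus V'$ has signature $(1,t-6)$, and every class of $W$ in the positive cone of $X$ is K\"ahler and belongs to $\cP(U_0)$.
\end{cor}

\section{Parabolic automorphisms and proof of Theorem \ref{thm:main}}

\subsection{Normal families and parabolic automorphisms}

\begin{lem}\label{lem:normal}
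Let $Y_j$ be fibres of the Kuranishi family of $Y\in\mathfrak M$ converging to $Y$, with symplectic forms $\sigma_j\to\sigma_Y$. Let $\theta_j$ be K\"ahler classes on $Y_j$ converging to a K\"ahler class on $Y$. Let $(U,\sigma)$ be a holomorphic symplectic manifold, and let $\iota_j:U\to Y_j$ be open embeddings such that $\iota_j^*\sigma_j=\sigma$ and $\theta_j\in\cP(\iota_j(U))$. Then the derivatives of the $\iota_j$ are locally uniformly bounded.
\end{lem}

\begin{proof}
Represent $\theta_j$ by K\"ahler forms $\omega_j$ converging smoothly to a K\"ahler form $\omega_Y$. Let $\omega_j+dd^c\psi_j$ be a positive current vanishing on $\iota_j(U)$, with $\sup\psi_j=0$. By Green's formula, the $\psi_j$ are bounded in $L^1$.

The functions $v_j=-\psi_j\circ\iota_j$ are non-negative and satisfy $dd^cv_j=\iota_j^*\omega_j$. Since $\iota_j$ is injective and preserves the volume forms $(\sigma\bar\sigma)^n$, they are bounded in $L^1(U)$. By the sub-mean value inequality, they are locally uniformly bounded.

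Suppose that the derivatives are unbounded on some compact set. Brody's reparametrization lemma then gives maps $h_j$ from discs of radius tending to infinity into a fixed compact subset of $U$, such that a subsequence of $\iota_j\circ h_j$ converges to a non-constant map $h:\C\to Y$. The forms $(\iota_j\circ h_j)^*\omega_j$ have uniformly bounded potentials. By Jensen's formula and passage to the limit,
\[\int_1^R\frac{dx}x\int_{|z|<x}h^*\omega_Y\]
is bounded independently of $R$. This is absurd.
\end{proof}

\begin{prop}\label{prop:parabolic}
Fix a period whose N\'eron--Severi lattice $\NS$ is hyperbolic. Let $f,e\in\NS$ satisfy $f\neq0$, $q(f)=q(f,e)=0$ and $q(e)<0$. Assume that every wall class in $\NS\cap f^\perp$ is orthogonal to $e$. Let $N\subset\NS_\R$ be a hyperbolic subspace which contains $f$ and $e$ and is not contained in a wall. Then there is $Y\in\mathfrak M$ with the given period such that:
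\begin{enumerate}
\item $N$ contains a K\"ahler class of $Y$;
\item for no non-empty open set $U\subset Y$ does $\cP(U)$ contain all the K\"ahler classes in $N$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose the sign of $f$ so that it lies in the closure of the positive cone. The classes $x$ in the positive cone with $q(x)>c_0\,q(x,f)^2$ form a convex set $\mathcal B$. If $x\in\mathcal B$ lies on a wall $\delta^\perp$, the Cauchy--Schwarz inequality in $x^\perp$ gives
\[q(\delta,f)^2\leq c_0\,q(x,f)^2/q(x)<1.\]
So only walls with $q(\delta,f)=0$ meet $\mathcal B$.

Pick $\theta\in N\cap\mathcal B$ on no wall, and let $Y$ be the manifold on which $\theta$ is K\"ahler. It is projective. The classes $\theta+cf$, for $c\geq0$, lie in $\mathcal B$ and in the chamber of $\theta$. Hence $f$ is nef.

The Eichler transvection
\[x\longmapsto x+q(x,f)e-q(x,e)f-\tfrac12q(e)q(x,f)f\]
is a Hodge isometry of $\Lambda$ of infinite order. It preserves $N$ and $\mathcal B$, and it fixes $f$, the class of $\sigma$, and every wall class in $\NS\cap f^\perp$. It therefore preserves the chamber of $\theta$. By Theorem \ref{thm:known}(1), one of its powers is induced by a symplectic automorphism $\phi$ of $Y$.

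Suppose that (2) fails for $U$. Then $\theta\in\cP(\phi^j(U))$ for all $j$. By Lemma \ref{lem:normal}, applied with $Y_j=Y$, the derivatives of the $\phi^j$ are locally bounded on $U$. We show that this is impossible.

The automorphism $\phi$ permutes the fibres of the Lagrangian fibration $\pi:Y\to\PP^n$ defined by $f$. A theorem of Lo Bianco \cite{LB} says that the induced automorphism of $\PP^n$ has finite order. The restriction of $H^2(Y,\Q)$ to a smooth fibre has rank one \cite{Mat16}, so a power of $\phi$ acts on the smooth fibres as automorphisms of polarized abelian varieties. After passing to a further power, $\phi$ acts on each smooth fibre $Y_b$ by a translation $\tau(b)\in H_1(Y_b,\R/\Z)$.

Over a small ball in the base, real-analytic Betti coordinates identify the fibration with a product by $\R^{2n}/\Z^{2n}$. In these coordinates $\phi^j(b,x)=(b,x+j\tau(b))$. Boundedness of the derivatives forces $\tau$ to be constant on an open set. By analyticity, $\tau$ is then a flat section over the whole smooth locus of $\pi$, so $\tau(b)$ is monodromy invariant.

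As $b_1(Y)=0$, the global invariant cycle theorem shows that the monodromy has no non-zero invariant in $H^1(Y_b,\R)\cong H_1(Y_b,\R)$. Its invariants in the torus $H_1(Y_b,\R/\Z)$ thus form a finite group. So $\phi$ has finite order, a contradiction.
\end{proof}

\subsection{Small Picard number}

\begin{prop}\label{prop:small}
If $X$ is projective and $t\geq12$, then $X$ has no gap.
\end{prop}

\begin{proof}
Suppose that it has one, and let $W$ and $U_0$ be as in Corollary \ref{cor:W}. Identify $\mathfrak{so}(\Lambda_\R)$ with $\ext\Lambda_\R$ by $(a\wedge b)x=q(a,x)b-q(b,x)a$. For a subspace $E\subset\Lambda_\R$, let $G_E$ be the connected group with Lie algebra $\ext E$. It preserves $E$ and fixes $E^\perp$ pointwise. The group $G_W=SO(W)^0$ is generated by unipotent one-parameter subgroups, and it fixes $\sigma$.

\smallskip
\emph{Step 1: there is a rational subspace $E$, with $W\subset E\subset F:=\R H\oplus T_\R$, such that $G_E$ lies in the closure of $\Gamma G_W$.}

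By Ratner's orbit closure theorem \cite{Ra}, in the form given in \cite[Proposition 3.2]{Sh}, this closure contains the identity component of the real points of the smallest $\Q$-subgroup of $SO(\Lambda_\Q)$ containing $G_W$. Let $\mathfrak l$ be its Lie algebra. We have $\ext W\subset\mathfrak l\subset\ext F$.

Write $F=W\oplus W'$, an orthogonal sum. The isotypic components of $\ext F$ under $G_W$ are $\ext W$, $W\otimes W'$ and $\ext W'$. Hence
\[\mathfrak l=\ext W\oplus(W\otimes W_1)\oplus\mathfrak k,\]
where $W_1\subset W'$ and where $\mathfrak k\subset\ext W'$ preserves $W_1$. Put $E=W\oplus W_1$. It is the smallest $\mathfrak l$-invariant subspace containing $W$. For $w\in W$ and $a,b\in W_1$ we have $[w\wedge a,w\wedge b]=q(w)\,a\wedge b$, so $\ext E\subset\mathfrak l$.

Let $E'\subset F_\C$ be a conjugate of $E_\C$ under an automorphism of $\C$. It is $\mathfrak l$-invariant. It meets $W_\C$ non-trivially, because $2\dim W=2t-10>t+1=\dim F$. As $W_\C$ is irreducible under $G_W$, it is contained in $E'$. Thus $E'=E_\C$, and $E$ is rational.

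\smallskip
\emph{Step 2: choice of a new period.}

The $G_E$-orbit of $W$ is open in the Grassmannian of $E$, since $W\otimes W_1$ surjects onto its tangent space at $W$. So $g_0W$ is rational for some $g_0\in G_E$. By Meyer's theorem, $g_0W$ contains a rational hyperbolic plane, spanned by integral isotropic vectors $f,f^*$. Choose non-zero integral vectors $e_1,e_2\in g_0W$ which are orthogonal to this plane and to each other. Put $e=e_1+ie_2$, where $i$ is a positive integer so large that $-q(e)>c_0\,q(e_1)^2$. Let
\[N=\langle f,f^*,e\rangle_\R,\qquad E_1=E\cap N^\perp.\]
The form $q$ has rank at least $\dim W-3\geq4$ on $E_1$.

The linear form $\lambda=q(g_0\sigma,\cdot)$ is non-zero on $E_1$. Otherwise $g_0\sigma$, and hence $\sigma$, would be orthogonal to $E$. But $E$ contains a non-zero vector of $T$.

We claim that the complex span of the orbit $G_{E_1}g_0\sigma$ contains $E_1$. It contains the vectors $(a\wedge b)g_0\sigma$ for $a,b\in E_1$, hence the hyperplane $\ker\lambda$ of $(E_1)_\C$. In the same way it contains the hyperplane $y^\perp\cap(E_1)_\C$ for every $y\in\ker\lambda$ outside the radical. Since $q$ has rank at least $3$ on $E_1$, these hyperplanes do not all coincide, and the claim follows.

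Thus, for a rational class $x$ not orthogonal to $E_1$, the analytic function $h\mapsto q(hg_0\sigma,x)$ on $G_{E_1}$ is not identically zero. Choose $h$ outside the zero sets of all these functions, and put $g=hg_0\in G_E$. Then $N\subset gW$, and the N\'eron--Severi lattice $\NS$ of the period $g\sigma$ satisfies
\[N\subset\NS_\R\subset E_1^\perp=N\oplus E^\perp.\]

We check the hypotheses of Proposition \ref{prop:parabolic}. Write a wall class in $\NS$ as $\delta=\delta_N+\delta'$, with $\delta_N\in N$ and $\delta'\in E^\perp$. The rational class $\delta'$ is orthogonal to $g\sigma$ and fixed by $g$. So it lies in $\NS(X)_\Q\cap H^\perp$, and $q(\delta')\leq0$. Since $H$ is ample on $X$, we cannot have $\delta=\delta'$. Hence no wall contains $N$.

If $q(\delta,f)=0$, then $\delta_N=af+be$. The number $b\,q(e_1)=q(\delta,e_1)$ is an integer, and $-b^2q(e)\leq c_0$. Our choice of $e$ forces $b=0$, so $q(\delta,e)=0$. Let $Y$ be the manifold with period $g\sigma$ provided by Proposition \ref{prop:parabolic}.

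\smallskip
\emph{Step 3: transport of the currents.}

By Step 1, $g$ is a limit of elements $g_j=\gamma_jh_j$ with $\gamma_j\in\Gamma$ and $h_j\in G_W$. Let $Y_j$ be the fibre with period $g_j\sigma=\gamma_j\sigma$ in the Kuranishi family $\cY$ of $Y$. Let $\theta\in N$ be a K\"ahler class of $Y$. The class $\theta_j=g_jg^{-1}\theta$ is of type $(1,1)$ on $Y_j$ and tends to $\theta$, so it is K\"ahler for large $j$.

The manifold $X$, marked by $\gamma_j$, has the same period and the same positive cone as $Y_j$. The class $\gamma_j^{-1}\theta_j=h_jg^{-1}\theta$ lies in $W$. By Corollary \ref{cor:W}, it is K\"ahler on $X$ and belongs to $\cP(U_0)$. Applying Theorem \ref{thm:known}(1) for one choice of $\theta$, we get isomorphisms $\iota_j:X\to Y_j$ inducing $\gamma_j$. For every choice of $\theta$ we then have $\theta_j\in\cP(\iota_j(U_0))$.

The symplectic forms $\iota_{j*}\sigma$ have classes $g_j\sigma$, so they converge to a symplectic form on $Y$. By Lemma \ref{lem:normal}, a subsequence of $\iota_j|_{U_0}$ converges locally uniformly to a map $U_0\to Y$. This map is symplectic, hence a local biholomorphism. So there is an open set $\cU_Y\subset\cY$ meeting $Y$ such that $\cU_Y\cap Y_j\subset\iota_j(U_0)$ for large $j$ in the subsequence. By \eqref{eq:closed}, every K\"ahler class of $Y$ in $N$ lies in $\cP(\cU_Y\cap Y)$. This contradicts Proposition \ref{prop:parabolic}.
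\end{proof}

\subsection{Large Picard number}
Let $X'\dashrightarrow X$ be a dominant rational map between projective manifolds of the same dimension. If $X$ has a gap, then so does $X'$: take the preimage of the gap in the locus where the map is defined and \'etale. In particular, having a gap is a birational property.

We also use the following observation. If $\rho\geq2$, a compact set of rays in the ample cone contains only finitely many rays whose primitive generator in $H_2(X,\Z)$ has square less than $q_0$. By Proposition \ref{prop:exist}, it follows that
\begin{equation}\label{eq:ample}
\text{if $\rho\geq2$ and $U$ is a gap, then $\cP(U)$ contains the ample cone.}
\end{equation}

\begin{prop}\label{prop:large}
If $X$ is projective and $\rho\geq5$, then $X$ has no gap.
\end{prop}

\begin{proof}
By Meyer's theorem, $\NS(X)$ contains a non-zero isotropic class. As at the beginning of the proof of Proposition \ref{prop:parabolic}, it is nef, up to sign, on some birational model. We may thus assume that $X$ has a Lagrangian fibration $\pi:X\to\PP^n$. Put $f=\pi^*c_1(\mathcal O(1))$, and let $H$ be an ample class.

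\smallskip
\emph{Step 1: twists.} We recall a construction from \cite{Mar14,VeDeg,AR}. A smooth $(1,0)$-form $\eta$ on an open subset of $\PP^n$ defines a vertical vector field $\xi$ by $\iota_\xi\sigma=\pi^*\eta$. Let $\tau_\eta$ be its flow at time one. These flows commute, they act by translations on the smooth fibres, and $\tau_\eta^*\sigma=\sigma+\pi^*d\eta$.

On the standard affine charts of $\PP^n$, write the Fubini--Study form as $d\eta_i$, where the differences $\eta_i-\eta_j$ are holomorphic. Reglue the preimages of the charts by the maps $\tau_{s(\eta_i-\eta_j)}$. This gives a holomorphic family $X^s$, $s\in\C$, of symplectic manifolds fibred over $\PP^n$, with $X^0=X$. The maps $\tau_{s\eta_i}$ glue to a diffeomorphism $X\to X^s$, which shows that the period of $X^s$ is $\sigma+sf$. For small $s$, the manifold $X^s$ is K\"ahler and belongs to $\mathfrak M$.

Take a small non-zero vector $k\in T_\Q$ and put $s_1=-p(k)/q(f,H)$. For rational $c\in[0,1]$, the class $H+ck$ has positive square and is of type $(1,1)$ on $X^{cs_1}$. So $X^{cs_1}$ is projective.

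Choose a multisection of $X^{s_1}$, of degree $\nu$, meeting a general fibre in $z_1,\dots,z_\nu$. For $m\equiv1\pmod\nu$, the formula
\[[m](x)=x+\frac{m-1}\nu\sum_i(x-z_i)\]
defines a dominant rational self-map of $X^{s_1}$ over $\PP^n$, and $[m]\circ\tau_\eta=\tau_{m\eta}\circ[m]$. Its restrictions over the charts therefore glue to a dominant meromorphic map $X^{s_1+s}\dashrightarrow X^{s_1+ms}$, for any $s$. Taking $s=-s_1/m$, we obtain a dominant rational map
\[X':=X^{(1-1/m)s_1}\dashrightarrow X.\]
It is enough to show that $X'$ has no gap when $m$ is a large prime congruent to $1$ modulo $\nu$.

\smallskip
\emph{Step 2: the lattice $\NS(X')$.} We have $\NS(X')\cap f^\perp=\NS(X)\cap f^\perp$, so $\NS(X')$ has rank $\rho$. Let $x\in\NS(X')$. Since $p$ is injective on $T_\Q$, the orthogonal projection of $x$ to $T_\Q$ is
\[\frac{q(f,x)}{q(f,H)}\cdot\frac{m-1}m\,k.\]
This vector pairs integrally with $T$. For $m$ large, it follows that $m$ divides $q(f,x)$. As $m$ does not divide $f$, it divides the discriminant of $\NS(X')$.

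Fix a negative definite sublattice of rank $3$ in $\NS(X)\cap f^\perp$; it exists because $\rho\geq5$. For $m$ large it is unimodular over the $m$-adic integers $\Z_m$, so it contains a hyperbolic plane over $\Z_m$. The projective quadric of $\NS(X')$ has the rational point $f$, and hence satisfies weak approximation. So there is a primitive isotropic $f'\in\NS(X')$ whose pairing with some element of $\NS(X')$ is prime to $m$.

Let $K=(\NS(X')\cap f'^\perp)/\Z f'$, a negative definite lattice of rank $\rho-2$. Over $\Z_m$, the lattice $\NS(X')$ is the orthogonal sum of $K$ and a hyperbolic plane. Hence $m$ divides the discriminant of $K$. If the wall classes in $\NS(X')\cap f'^\perp$ spanned $K_\Q$, Hadamard's inequality would bound this discriminant by $c_0^{\rho-2}$ in absolute value. For larger $m$ they do not span. We can then find $e\in\NS(X')\cap f'^\perp$, with $q(e)<0$, orthogonal to all of them.

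Apply Proposition \ref{prop:parabolic} to $f'$, $e$ and $N=\NS(X')_\R$. The resulting manifold $Y$ is birational to $X'$, and it has no gap by \eqref{eq:ample}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $\rho+t=23$, so either $\rho\geq5$ or $t\geq19$. Statement (1) follows from Propositions \ref{prop:small} and \ref{prop:large}.

For (2), let $D$ be a prime uniruled divisor meeting $U$. If $D$ is proportional to $H$, a multiple of $D$ has the required property. Otherwise the classes $aH-D$, for large integers $a$, are ample and span distinct rays converging to the ray of $H$. For $a$ large, the primitive generator of such a ray in $H_2(X,\Z)$ has square at least $q_0$. By Proposition \ref{prop:exist}, some multiple $b(aH-D)$ is then linearly equivalent to a uniruled divisor $D'$. The divisor $bD+D'\in|abH|$ is uniruled and meets $U$.
\end{proof}

For the generalized Kummer type the maximal Picard number is $5$. Proposition \ref{prop:large} and the proof of (2) apply unchanged, which proves Remark \ref{rmk:kummer}.

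\section{Some open questions}

The divisor $D'$ in the last proof serves only to correct the class of $D$, and the method does not show that it can be dispensed with.

\begin{ques}
Can the divisor in Theorem \ref{thm:main}(2) be chosen prime when $\rho\geq2$?
\end{ques}

A positive answer would imply \cite[Conjecture 1.2]{BMP} for the $K3^{[n]}$-type.

The condition $t\geq12$ in Proposition \ref{prop:small} is used to compensate for the exponent in Corollary \ref{cor:gap}, which in turn reflects the exponential bound of Lemma \ref{lem:degree}. It cannot be satisfied when $b_2=7$.

\begin{ques}
Does Theorem \ref{thm:main} hold for varieties of generalized Kummer type of Picard number at most $4$, and for O'Grady's two deformation types?
\end{ques}

\end{document}
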